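\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Cc}{\widehat{\C}}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\Circle}{\mathbb{S}^1}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\df}{def}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{\textsc{Remark}}
\numberwithin{equation}{section}

\title[Removable Julia Sets]{A Topological Characterization of Removable Postcritically Finite Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which postcritically finite rational maps have conformally removable Julia sets. The Julia set is removable if and only if it does not contain uncountably many Jordan curves that pairwise meet in countable sets. For example, every critically fixed rational map has a removable Julia set, while the Newton map of $z^d-1$ with $d\ge3$ does not.

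The proof grows connected families of Fatou components by pulling back. Either one family exhausts the Fatou set, or the way in which the families are separated yields a non-M\"obius homeomorphism of the sphere that is conformal on the Fatou set.
\end{abstract}
\maketitle

\section{Introduction}

A long-standing problem of geometric function theory is to decide which compact sets are conformally removable. For Julia sets the question arises whenever a conjugacy or a mating is known to be conformal on the Fatou set only. No simple answer is possible for arbitrary compact sets, since the removable ones do not form a Borel family \cite{BishopHard}. For Julia sets there are examples of both kinds: those of postcritically finite polynomials are removable, and Sierpi\'nski carpets are not. In this paper we settle the problem for all postcritically finite rational maps.

\begin{definition}[Removable set]
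A compact set $K\subset\Cc$ is \emph{conformally removable} if every homeomorphism of $\Cc$ that is conformal on $\Cc\sm K$ is a M\"obius transformation. It is \emph{Sobolev removable} if every continuous function on $\Cc$ that belongs to $W^{1,2}(\Cc\sm K)$ belongs to $W^{1,2}(\Cc)$.
\end{definition}

The whole sphere is not removable in either sense, so we only consider maps with non-empty Fatou set. The answer depends on how the Fatou components are attached to each other. Here and below, finite and empty sets count as countable.

\begin{definition}[Splitting]
A \emph{splitting} of the Fatou set is a partition into at least two classes, each a union of Fatou components, such that the closures of any two classes have countable intersection.
\end{definition}

\begin{Theorem}[Removable Julia sets]
\label{Thm_Main}
Let $f$ be a postcritically finite rational map of degree at least two with Julia set $J\ne\Cc$. The following are equivalent:
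\begin{enumerate}
\item\label{M1} $J$ is conformally removable;
\item\label{M2} $J$ is Sobolev removable;
\item\label{M3} the Fatou set of $f$ has no splitting;
\item\label{M4} $J$ does not contain uncountably many Jordan curves whose pairwise intersections are countable.
\end{enumerate}
\end{Theorem}

Condition \eqref{M4} involves neither the dynamics nor the embedding of $J$. So if two postcritically finite Julia sets are homeomorphic, then both are removable or neither is. The four conditions are invariant under quasiconformal homeomorphisms of the sphere. The theorem therefore also holds for every hyperbolic rational map with connected Julia set, because such a Julia set is a quasiconformal image of a postcritically finite one \cite{McMullen,MSS}.

Our second result shows that both answers occur for familiar maps. A rational map is \emph{critically fixed} if it fixes each of its critical points. In general such a map has no completely invariant Fatou component.

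\begin{Theorem}[Two families]
\label{Thm_Examples}
The Julia set of every critically fixed rational map of degree at least two is conformally removable. For $d\ge3$, the Julia set of the Newton map of $z^d-1$ is not conformally removable.
\end{Theorem}

The plan of the proof resembles an argument in the work of Drach, Mikulich, R\"uckert and Schleicher on Newton maps \cite{DMRS}. They pull back a graph in the immediate basins and keep the part that stays attached to it. Everything is decided by the first preimages of a single point: once these are attached, so are all iterated preimages, and a first preimage that is never attached is cut off by an infinite nest. We use a stronger notion of attachment, which essentially asks for uncountably many points of contact. If all first preimages of a base point are attached in this sense, then pulling back gives a tree that forces removability. In \cite{DMRS} the other alternative is shown to be impossible. Here it does occur, and it is the source of non-removability.

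Removability of Julia sets has been studied by many authors. Positive results are due to Jones \cite{Jones}, Jones and Smirnov \cite{JS}, Kahn \cite{Kahn}, Graczyk and Smirnov \cite{GS}, and Lyubich, Merenkov, Mukherjee and Ntalampekos \cite{LMMN}; they concern Julia sets that bound a single Fatou component. Ntalampekos proved non-removability of the Sierpi\'nski gasket \cite{Gasket}, of all Sierpi\'nski carpets \cite{Carpets}, and recently of all images of the gasket under homeomorphisms of the plane \cite{CNED}. The last paper also contains recent work on Sobolev removability of general sets; our contribution is the equivalence with the topological conditions \eqref{M3} and \eqref{M4}. That large contact sets between complementary components can force removability was shown for $\mathrm{SLE}$ by Kavvadias, Miller and Schoug \cite{KMS}. Grouping Fatou components by ordinary contact underlies the decompositions in \cite{DHS,CGZ}. Our tools include geometric coding trees \cite{Przytycki}, the shadow argument of \cite{JS}, a finite automaton in the spirit of the nucleus of a contracting group \cite{Nekrashevych}, and systems of annuli as in \cite{McMullen,CPT}.

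\smallskip
Section~\ref{Sec_Summable} contains a sufficient condition for removability. In Section~\ref{Sec_Clusters} we group the Fatou components into clusters and show that different clusters have countable contact. Section~\ref{Sec_Cells} contains a sufficient condition for non-removability and uses no dynamics. We prove Theorem~\ref{Thm_Main} in Section~\ref{Sec_Proof} and Theorem~\ref{Thm_Examples} in Section~\ref{Sec_Examples}.

\subsection{Notation}
Let $f$ be postcritically finite of degree $d\ge2$, with postcritical set $P$, Julia set $J$ and Fatou set $F\ne\emptyset$. We write $f^n$ for the iterates. After passing to an iterate and conjugating, we may assume that all periodic Fatou components are fixed and that $\infty$ is a superattracting fixed point. Diameters are spherical unless stated otherwise. A family of sets is \emph{null} if for each $\varepsilon>0$ only finitely many of its members have diameter greater than $\varepsilon$.

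The first two of the following facts are standard \cite[\S19]{Milnor}. The third is a special case of the main result of \cite{PR}.

\begin{proposition}[Expansion]
\label{Prop_Expansion}
\leavevmode
\begin{enumerate}
\item The Fatou components form a null family of simply connected domains with locally connected boundaries. Each is eventually mapped onto the immediate basin of a superattracting fixed point.
\item The complement of the attracting fixed points has a regular holomorphic branched covering $\pi$ by a surface $\mathcal U$, the hyperbolic or the Euclidean plane, which is ramified only over $P$ and has the following properties. If $w\in\mathcal U$, $\pi(w)\notin P$ and $f^n(z)=\pi(w)$, then there is a holomorphic map $G\colon\mathcal U\to\mathcal U$ with $f^n\circ\pi\circ G=\pi$ and $\pi(G(w))=z$. For each bounded $B\subset\mathcal U$ there are $c>0$ and $\lambda>1$ such that, for all these maps, the diameter of $G(B)$ in $\mathcal U$ and the Euclidean diameter of $\pi(G(B))$ are at most $c\lambda^{-n}$.
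\item The upper box dimension of $J$ is less than $2$. \qed
\end{enumerate}
\end{proposition}

A \emph{lift of level $n\ge0$} of a path $\alpha$ in $\Cc\sm P$ is a path $\alpha'$ with $f^n\circ\alpha'=\alpha$. It is determined by $n$ and either of its endpoints. Two paths are \emph{equivalent} if they have the same initial point and if their lifts of equal level with a common initial point always have a common terminal point. This relation is compatible with concatenation, reversal and lifting. Paths that are homotopic in $\Cc\sm P$ relative to their endpoints are equivalent.

The \emph{size} of $\alpha$ is the diameter of a path $\tilde\alpha$ in $\mathcal U$ with $\pi\circ\tilde\alpha=\alpha$. The lifts of $\alpha$ are the paths $\pi\circ G\circ\tilde\alpha$. Hence their sizes and diameters decay exponentially with the level, and the equivalence class of $\alpha$ depends only on the endpoints of $\tilde\alpha$. In particular, \emph{paths of bounded size with given endpoints fall into finitely many equivalence classes.}

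We also need some classical plane topology \cite[Chapters I and VI]{Whyburn}.

\begin{proposition}[Locally connected continua]
\label{Prop_Topology}
Let $K\subset\Cc$ be a continuum with more than one point.
\begin{enumerate}
\item $K$ is locally connected if and only if, for every $\varepsilon>0$, it is a finite union of connected sets of diameter less than $\varepsilon$.
\item If $K$ is locally connected and has no cut point, then the components of $\Cc\sm K$ are Jordan domains.
\item If $K$ is locally connected and separates two points, then it contains a Jordan curve that separates them. \qed
\end{enumerate}
\end{proposition}

\section{Summable Paths and Removability}
\label{Sec_Summable}

Let $\mathcal H$ be the space of continuous real functions on $\Cc$ that are harmonic on $F$ and satisfy $\int_F|\nabla u|^2<\infty$. For a path $\alpha$ put $\Delta_u(\alpha)=u(\alpha(1))-u(\alpha(0))$.

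\begin{definition}[Summable path]
A path $\alpha$ in $\Cc\sm P$ with endpoints in $F$ is \emph{summable} if $\sum_{\alpha'}\Delta_u(\alpha')^2<\infty$ for every $u\in\mathcal H$, where $\alpha'$ runs through the lifts of $\alpha$ of all levels.
\end{definition}

Summability is preserved by equivalence, concatenation, reversal and lifting.

\begin{lemma}[Paths in the Fatou set]
\label{Lem_Fatou}
Every path in $F\sm P$ is summable.
\end{lemma}

\begin{proof}
We may assume that the path $\alpha$ lies in a round open disk $B$ with $\ol B\subset F\sm P$. For every branch $g$ of $f^{-n}$ on $B$, the interior gradient estimate for $u\circ g$ gives $\Delta_u(g\circ\alpha)^2\le c\int_{g(B)}|\nabla u|^2$, with $c$ independent of $g$. The sets $g(B)$ are disjoint for fixed $n$, and $f^m(B)\cap B=\emptyset$ for all large $m$. So these sets have bounded overlap.
\end{proof}

The next lemma allows summable paths to cross the Julia set.

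\begin{lemma}[Doubling]
\label{Lem_Doubling}
Let $\gamma$ be a path in $\Cc\sm P$ with endpoints in $F$, and let $\gamma_1\ne\gamma_2$ be lifts of $\gamma$ of the same level $p\ge1$. Suppose that for $i=1,2$ the path $\gamma$ is equivalent to $a_i\gamma_ib_i$, where $a_i$ and $b_i$ are summable. Then $\gamma$ is summable.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the set of all lifts of $\gamma$. If $\gamma'\in\mathcal L$ has level $n$, lift $a_i\gamma_ib_i$ by $f^n$ to a path $a_i'\gamma_i'b_i'$ with the same endpoints as $\gamma'$. Then $\gamma_i'\in\mathcal L$ has level $n+p$. It determines $i$, because $f^n\circ\gamma_i'=\gamma_i$, and it then determines $a_i'$ and $\gamma'$. Therefore the operator
\[
(Tx)(\gamma')=\tfrac12\bigl(x(\gamma_1')+x(\gamma_2')\bigr)
\]
has norm at most $1/\sqrt2$ on $\ell^2(\mathcal L)$.

Let $u\in\mathcal H$ and regard $x=\Delta_u$ as a function on $\mathcal L$. Since $a_i$ and $b_i$ are summable, $e=x-Tx$ lies in $\ell^2(\mathcal L)$. Since $u$ is uniformly continuous and lifts shrink, $T^kx\to0$ pointwise. Hence $x=\sum_{k\ge0}T^ke\in\ell^2(\mathcal L)$.
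\end{proof}

Now we show that it suffices to reach the first preimages of one point. The last step of the proof adapts the argument of Jones and Smirnov \cite{JS}.

\begin{proposition}[First preimages suffice]
\label{Prop_Removable}
Suppose that some $z_0\in F\sm P$ is joined to each point of $f^{-1}(z_0)$ by a summable path. Then $J$ is Sobolev removable and conformally removable.
\end{proposition}

\begin{proof}
Fix one such path for each preimage. Their lifts form an abstract rooted tree whose vertices of level $n$ are the points of $f^{-n}(z_0)$. Every infinite ray in this tree converges to a point of $J$. Every point of $J$ is a limit of vertices, so by a diagonal argument it is the limit of a ray. Let the \emph{shadow} $S(v)$ be the compact set of limits of the rays through $v$. The shadows of each level cover $J$. In this proof we use the Euclidean metric.

\textsc{Step 1.} We show that $\sum_v(\diam S(v))^2<\infty$. The rays from $z_0$ have size at most some $r$. Let $B\subset\mathcal U$ be the ball of radius $r+1$ around a point $w\in\pi^{-1}(z_0)$. For $v$ of level $n$, Proposition~\ref{Prop_Expansion} provides $g_v=\pi\circ G$ with $f^n\circ g_v=\pi$ and $g_v(w)=v$. The shadow $S(v)$ lies in the image under $g_v$ of the closed ball of radius $r$. So Cauchy's estimate gives $(\diam S(v))^2\le c\int_B|g_v'|^2$.

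If $\pi(w')\notin P$, then the points $g_v(w')$ with $v$ of level $n$ are distinct. As $\pi$ has bounded valence on $B$, the sum of the integrals over level $n$ is at most a constant times the area of $\bigcup_v g_v(B)$. This set lies within distance $c\lambda^{-n}$ of $J$. Its area decays exponentially by Proposition~\ref{Prop_Expansion}(3).

\textsc{Step 2.} Let $u_0\in W^{1,2}(F)$ be real and continuous on $\Cc$. In each Fatou component, replace $u_0$ by the harmonic function with the same boundary values. The resulting function $u$ is continuous because the components form a null family, and it lies in $\mathcal H$ by the Dirichlet principle. The difference $u_0-u$ vanishes on $J$, so the functions $\max(\pm(u_0-u)-\varepsilon,0)$ have compact support in $F$. Letting $\varepsilon\to0$ shows that $u_0-u\in W^{1,2}(\Cc)$. It remains to treat $u$.

\textsc{Step 3.} Let $\delta(v)$ be the absolute difference between the values of $u$ at $v$ and at its parent. By hypothesis $\sum\delta(v)^2<\infty$, so $\sum\delta(v)\diam S(v)<\infty$. Thus almost every horizontal and almost every vertical line $L$ satisfies
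\begin{equation}
\label{Eq_Line}
\sum_{S(v)\cap L\ne\emptyset}\delta(v)<\infty ,
\end{equation}
and $|\nabla u|$ is integrable on bounded parts of $L\cap F$.

Fix a segment $[a,b]\subset L$ and a level $n$, and put $y_0=a$. As long as $(y_{j-1},b]$ meets $J$, let $x_j$ be the infimum of this intersection. Choose a vertex $v_j$ of level $n$ whose shadow contains $x_j$ and meets $(y_{j-1},b]$, and let $y_j$ be the last point of $S(v_j)$ in $[a,b]$. The $v_j$ are distinct, so the process stops. Outside the intervals $[x_j,y_j]$, the segment $(a,b]$ lies in $F$. Following rays from $v_j$ to $x_j$ and to $y_j$, we find
\[
|u(b)-u(a)|\le\int_{[a,b]\cap F}|\nabla u|\;+\;2\sum_{\substack{v\text{ of level}>n\\ S(v)\cap L\ne\emptyset}}\delta(v).
\]
By \eqref{Eq_Line} the last sum tends to $0$ as $n\to\infty$. So $u$ is absolutely continuous on almost all lines and has square integrable partial derivatives. This proves Sobolev removability.

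Finally, let $h$ be a homeomorphism of $\Cc$ that is conformal on $F$, normalized by $h(\infty)=\infty$. By the area formula $h'$ is square integrable on bounded parts of $F$, so $h\in W^{1,2}_{\mathrm{loc}}(\C)$. As $J$ has area zero, $h$ is holomorphic by Weyl's lemma.
\end{proof}

\section{Clusters of Fatou Components and their Common Boundaries}
\label{Sec_Clusters}

We now define what it means for two Fatou components to be attached. Call a path \emph{rigid} if it is summable and if, for each of its lifts and every splitting of $F$, the two endpoints of the lift lie in the same class. Rigidity is preserved by equivalence, concatenation, reversal and lifting, and paths in $F\sm P$ are rigid.

\begin{definition}[Chain]
Let $C\supset P$ be a countable set with $f^{-1}(C)=C$. A \emph{chain} is a path $\alpha\colon[0,1]\to\Cc\sm C$ with endpoints in $F$ such that $\alpha^{-1}(F)$ is dense, and such that $f^m\circ\beta$ is rigid for every $m\ge0$ and every subpath $\beta$ of $\alpha$ with endpoints in $F$.
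\end{definition}

Concatenations, reversals, lifts and forward images of chains are chains, and so are subpaths with endpoints in $F$. If $U$ is a Fatou component, then $U\sm C$ is path connected and all paths in it are chains. So being joined by a chain is an equivalence relation on the Fatou components.

This relation can only become finer when $C$ grows. For each pair of components that is inequivalent for some choice of $C$, pick one such choice, and let $C$ contain all these countably many sets. \emph{Then enlarging $C$ no longer changes the relation.}

\begin{definition}[Cluster]
A \emph{cluster} is the union of the Fatou components in one equivalence class. For a cluster $X$, we write $X^\circ$ for the union of the images of all chains with endpoints in $X$.
\end{definition}

The set $X^\circ$ is path connected and $X\sm C\subset X^\circ\subset\ol X\sm C$. By path lifting, $f$ maps each cluster onto a cluster. Every cluster $X$ is eventually mapped onto a \emph{fixed} cluster, that is, one that contains a fixed Fatou component. The least number of iterations needed is the \emph{generation} of $X$. There are finitely many clusters of each generation.

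In each fixed cluster $X_0$ choose a base point outside $C$, and choose one chain from the base point to each of its preimages in $X_0$. We call these chains the \emph{generators} of $X_0$. Let $X$ have generation $k$, with $f^k(X)=X_0$. A \emph{vertex of level $n\ge k$} of $X$ is a point of $X$ that is mapped by $f^n$ to the base point. If $n>k$, then exactly one lift of level $n-1$ of a generator ends at this vertex, and it starts at a vertex of level $n-1$. We obtain finitely many abstract trees, rooted at the vertices of level $k$. Their infinite rays converge to points of $\partial X$.

\begin{lemma}[Structure of clusters]
\label{Lem_Structure}
Let $X$ be a cluster of generation $k$.
\begin{enumerate}
\item Every point of $\partial X$ is the limit of a ray of $X$.
\item $\ol X$ is a locally connected continuum without cut points.
\item If $X$ has $N$ vertices of level $k$, then $\diam X\le N\varepsilon_k$, where $\varepsilon_k\to0$ is a sequence that does not depend on $X$.
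\end{enumerate}
\end{lemma}

\begin{proof}
For each fixed Fatou component $W$, choose a chain from a point $b_W\in W$ to the base point of its cluster. For a component $U\subset X$, let $n(U)\ge k$ be the first time at which $U$ is mapped onto a fixed component $W$. For $n\ge n(U)$, each point of $U\cap f^{-n}(b_W)$ is joined to a vertex of level $n$ by a lift of the chosen chain, and this lift is exponentially small in $n$.

In B\"ottcher coordinates one sees that the sets $U\cap f^{-n}(b_W)$ accumulate at every point of $\partial U$. A point of $\partial X$ that lies on no such $\partial U$ is a limit of components $U\subset X$ with $n(U)\to\infty$ and $\diam U\to0$. So every point of $\partial X$ is a limit of vertices, and a diagonal argument gives (1).

Fix $m\ge k$. Attach each $U\subset X$ with $n(U)\ge m$ to a vertex of level $n(U)$ as above, and follow the tree back to level $m$. The closure of everything attached in this way to one vertex of level $m$ is a connected subset of $\ol X$. Its diameter is at most some $\varepsilon_m$, where $\varepsilon_m\to0$ independently of $X$. These finitely many sets, together with the finitely many $\ol U$ with $n(U)<m$, cover the connected set $\ol X$. This gives local connectivity by Proposition~\ref{Prop_Topology}(1), and for $m=k$ it gives (3).

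Finally, given $z\in\ol X$, add the grand orbit of $z$ to $C$. Then $X^\circ$ is a connected dense subset of $\ol X\sm\{z\}$, so $z$ is not a cut point.
\end{proof}

The main result of this section says that clusters cannot be merged any further.

\begin{theorem}[Countable contact]
\label{Thm_Contact}
If $X\ne Y$ are clusters, then $\ol X\cap\ol Y$ is countable.
\end{theorem}

The idea is as follows. When a point of contact is magnified by the dynamics, only finitely many configurations can appear. If there are uncountably many points of contact, then one of these configurations contains two smaller copies of itself, and Lemma~\ref{Lem_Doubling} applies.

\begin{proof}
Suppose that $\ol X\cap\ol Y=\partial X\cap\partial Y$ is uncountable. Choose $k$ such that $X_0=f^k(X)$ and $Y_0=f^k(Y)$ are fixed, and let $x_0,y_0$ be their base points. For $z\in(\partial X\cap\partial Y)\sm C$, choose a ray of $X$ and a ray of $Y$ that converge to $z$. For $n\ge k$, let $\alpha_z^n$ be the path that runs along the first ray from its vertex of level $n$ to $z$, and then back along the second ray to its vertex of level $n$.

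The path $\gamma_n(z)=f^n\circ\alpha_z^n$ joins $x_0$ to $y_0$ in $\Cc\sm C$. It consists of a ray of $X_0$ and a ray of $Y_0$, so its size is bounded independently of $z$ and $n$. Hence these paths fall into finitely many equivalence classes. Let $\mathcal N$ be a set of representatives.

We make $\mathcal N$ into a finite directed graph. For generators $a$ of $X_0$ and $b$ of $Y_0$, draw an arrow from $\gamma$ to $\gamma'$ with label $(a,b)$ if $\gamma$ is equivalent to $a\gamma''b^{-1}$ for a lift $\gamma''$ of $\gamma'$ of level one. The first and the second labels of an infinite walk define rays from $x_0$ and from $y_0$. Their vertices of level $j$ are joined by a lift of level $j$ of an element of $\mathcal N$, so both rays converge to the same point. We call it the \emph{limit} of the walk, and we call $\gamma\in\mathcal N$ \emph{rich} if the walks starting at $\gamma$ have uncountably many limits.

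\textsc{Step 1.} \emph{Every rich $\gamma$ is rigid.} The walks from $\gamma$ have uncountably many sequences of first labels. We claim that some $\gamma^*$ reachable from $\gamma$ is the starting point of two closed walks of equal length with different words of first labels. Otherwise, comparing suitable powers of closed walks shows that all walks that start at a reachable element and return to it infinitely often have the same first labels. Every infinite walk ends in a walk of this kind, so there would be only countably many sequences.

Different words of length $p$ lead to different vertices of level $p$ of $X_0$. So the two closed walks give the hypothesis of Lemma~\ref{Lem_Doubling} for $\gamma^*$. Hence $\gamma^*$ is summable, and going back along the arrows shows that $\gamma$ is summable.

Now fix a splitting and a lift $\gamma'$ of $\gamma$ of level $n$. For a walk from $\gamma$, lift its two rays by $f^n$, starting at the two endpoints of $\gamma'$. The lifted rays converge to a common point, which $f^n$ maps to the limit of the walk. They are concatenations of rigid paths, so their vertices remain in the classes of the respective endpoints of $\gamma'$. The closures of these two classes thus share uncountably many points, and the classes are equal.

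\textsc{Step 2.} The classes of $\gamma_n(z),\gamma_{n+1}(z),\dots$ form a walk with limit $f^n(z)$. So only countably many $z$ have some $\gamma_n(z)$ that is not rich. Choose any other $z$. We claim that $\alpha_z^k$ is a chain.

A subpath with endpoints in $F$ either lies in a finite part of one of the rays, and then it is a chain, or it consists, for every large $n$, of a chain followed by $\alpha_z^n$ and another chain. For $n\ge m$, the path $f^m\circ\alpha_z^n$ is a lift of $\gamma_n(z)$, and so it is rigid by Step~1. This proves the claim. But $\alpha_z^k$ joins $X$ to $Y$, a contradiction.
\end{proof}

From now on we assume that $C$ contains the common boundary points of all pairs of distinct clusters. Then
\begin{equation}
\label{Eq_Disjoint}
\text{the connected set }X\cup X^\circ\text{ is disjoint from }\ol Y\text{ whenever }X\ne Y.
\end{equation}

\section{Cell Systems Are Not Removable}
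\label{Sec_Cells}

A \emph{core} of a Jordan domain $D$ is a Jordan domain $\Omega\subset D$ such that $E=\partial\Omega\cap\partial D$ is countable and has at least three points. The set $E$ has the same cyclic order on both curves. Each component of $\partial D\sm E$, called a \emph{gap}, bounds a Jordan domain together with the corresponding component of $\partial\Omega\sm E$. These domains are the \emph{lenses} of the core. They are the components of $D\sm\ol\Omega$, they form a null family, and their closures meet only in $E$.

\begin{definition}[Cell system]
A \emph{cell system in a compact set $K$} is a non-empty family of Jordan domains with boundaries in $K$, called \emph{cells}, with the following property. For every cell $D$, every finite set $E_0\subset\partial D$ and every $\eta>0$, there is a core of $D$ with $E\supset E_0$ whose lenses are all cells of diameter less than $\eta$.
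\end{definition}

\begin{proposition}[Cell systems]
\label{Prop_Cells}
If there is a cell system in $K$, then $K$ is not conformally removable, and it contains uncountably many Jordan curves with pairwise countable intersections.
\end{proposition}

Here is an outline. Suppose that a homeomorphism has been fixed on the boundary of a cell. We map a core conformally onto a star whose tips are the prescribed images of $E$. The lenses then become the thin sectors between the arms of the star. Measured from its own midpoint, such a sector has only half the radius of the image of the cell, so repeating the construction makes the images of the cells shrink. The use of stars is inspired by the collapse of triangles to tripods in \cite{Gasket}.

\subsection{Interpolation by Stars}
Bishop \cite{BishopInterpolation} showed that boundary values of conformal maps can be prescribed on compact sets of logarithmic capacity zero. We only need countable sets, but we need to control the shape of the image.

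Let $E\subset\Circle$ be compact and countable, with at least three points. For a continuous real function $R$ on $\Circle$, let $\df R$ be the supremum of $R(b)-\max(R(a),R(c))$ over all $a,b,c$ that lie in this order in the closure of a gap of $E$. Note that $|\df R-\df R'|\le2\|R-R'\|_\infty$.

A \emph{chart} of a closed Jordan domain $Q$ is an orientation-preserving homeomorphism $g\colon\ol\disk\to Q$. A chart $g$ and a continuous function $R\colon\Circle\to(0,1]$ form a \emph{conformal pair} if $\zeta\mapsto g(R(\zeta)\zeta)$ is the boundary function of a conformal map from $\disk$ onto $g(W_R)$, where $W_R=\{r\zeta:\zeta\in\Circle,\ 0\le r<R(\zeta)\}$.

\begin{lemma}[Interpolation]
\label{Lem_Interpolation}
For every chart $g_*$ of $Q$ and every $\eta>0$, there is a conformal pair $(g,R)$ such that $g=g_*$ on $\Circle$, the charts $g$ and $g_*$ are uniformly $\eta$-close, $R^{-1}(1)=E$, and $\df R\le\eta$.
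\end{lemma}

\begin{proof}
We may assume that $Q\subset\C$. We work with the charts that agree with $g_*$ on $\Circle$. They form a complete metric space if we add the uniform distance of two charts to that of their inverses.

To start, let $R_0$ be a small constant $\rho$. A Riemann map of $g_*(\rho\disk)$ has boundary function $g_*(\rho\tau(\zeta))$ for a circle homeomorphism $\tau$. Let $T$ be a homeomorphism of $\ol\disk$ that preserves each circle $|z|=r$, acts by $\tau$ for $r\le\rho$, and is the identity for $r\ge2\rho$. Then $g_0=g_*\circ T$ is uniformly close to $g_*$, the pair $(g_0,R_0)$ is conformal, and $\df R_0=0$.

\textsc{Step 1.} \emph{Let $(g,R)$ be conformal with $R<1$, let $q\in E$ and $R(q)<t<1$, let $N$ be a neighborhood of $q$, and let $\delta>0$. Then there is a conformal pair $(g',R')$ with $g'$ within $\delta$ of $g$, with $R'(q)=t$, and with}
\begin{equation}
\label{Eq_Spike}
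R-\delta\le R'<1,\qquad R'\le R+\delta\ \text{ outside }N,\qquad \df R'\le\df R+2\delta .
\end{equation}

Let $\beta$ be a tent function with peak value $t$ at $q$ that vanishes outside a short arc $I$ around $q$, and put $S=\max(R,\beta)$. Let $\Phi$ be the conformal map of the pair $(g,R)$. Let $\Psi\colon\disk\to g(W_S)$ be the Riemann map with $\Psi(0)=\Phi(0)$ and $\Psi(q)=g(tq)$. Its boundary function is $g(S(\tau(\zeta))\tau(\zeta))$, where $\tau$ is an orientation-preserving circle homeomorphism that fixes $q$.

We have $g(W_R)\subset g(W_S)$, and the two boundaries agree over $\Circle\sm I$. By monotonicity of harmonic measure, the lengths satisfy $|\tau^{-1}(A)|\ge|A|-|I|$ for every arc $A$. Applying this also to the complementary arc shows that $\tau$ tends uniformly to the identity as $|I|\to0$.

Put $R'=S\circ\tau$ and $g'=g\circ T$, where $T$ acts by $\tau$ on the circles $|z|=r\le\max S$ and interpolates linearly to the identity on $\Circle$. This is a conformal pair. As $\beta\circ\tau$ has its only peak at a point of $E$, we have $\df(\beta\circ\tau)=0$, and hence $\df R'\le\df(R\circ\tau)$. So all requirements hold if $I$ is short enough.

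\textsc{Step 2.} \emph{Let $(g,R)$ be conformal with $R<1$, let $s<1$, let $N$ be a neighborhood of $E$, and let $\delta>0$. Then there is a conformal pair $(g',R')$ with $g'$ within $\delta$ of $g$ that satisfies \eqref{Eq_Spike} and $R'>s$ on $E$.}

Enumerate $E=\{q_1,q_2,\dots\}$. At stage $j$, use Step~1 if necessary to make the current function exceed $s$ at $q_j$. It then exceeds $s$ on a closed arc $A_j$ that contains $q_j$ in its interior. Choose the successive errors so small that their sum is less than $\delta$ and that the function continues to exceed $s$ on all earlier arcs. By compactness, finitely many $A_j$ cover $E$, and we stop as soon as they do.

\textsc{Step 3.} Put $s_k=1-2^{-k}$. Obtain $(g_k,R_k)$ from $(g_{k-1},R_{k-1})$ by Step~2, with $s=s_k$, with an error $\delta_k$, and with the set $N_k$ of points that are within $1/k$ of $E$ and satisfy $R_{k-1}>s_{k-1}$. Then $\|R_k-R_{k-1}\|_\infty\le\delta_k+2^{1-k}$. Choose the errors with small sum and such that
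\[
\sum_{j>k}\delta_j<\min(\min R_k,\ 1-\max R_k)\qquad\text{for all }k.
\]
Then $(g_k,R_k)$ converges to a pair $(g,R)$ with $R>0$ and $R=1$ on $E$. A point outside $E$ lies in only finitely many $N_k$, so $R<1$ there. By the maximum principle the conformal maps converge uniformly. The limit is holomorphic and injective on $\Circle$, so it is conformal by the argument principle.
\end{proof}

\subsection{Shrinking the Cells}
We say that a closed Jordan domain has \emph{$\varepsilon$-radius at most $n$} if it has a chart $g$ such that each path $r\mapsto g(r\zeta)$, $0\le r\le 1$, is a concatenation of $n$ paths of diameter less than $\varepsilon$. The $\varepsilon$-radius is always finite. It equals $1$ if the diameter is less than $\varepsilon$, and if it equals $1$, then the diameter is at most $2\varepsilon$.

\begin{lemma}[Halving]
\label{Lem_Halving}
Let $D$ be a cell and let $h$ be an orientation-preserving homeomorphism of $\Cc$ such that $h(\ol D)$ has $\varepsilon$-radius at most $n$. Then there are a core $\Omega$ of $D$, whose lenses are cells of arbitrarily small diameter, and a homeomorphism $h'$ of $\Cc$ with the following properties: $h'=h$ outside $D$, the map $h'$ is conformal on $\Omega$, and the image of every closed lens has $\varepsilon$-radius at most $\lceil n/2\rceil$.
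\end{lemma}

\begin{proof}
Let $g_*$ be a chart of $h(\ol D)$ that realizes the bound $n$. By compactness there is $\eta>0$ with the following property. For every closed arc $I\subset\Circle$ with $\diam g_*(I)<\eta$ there are $0=s_0<\dots<s_n=1$ such that the sets
\begin{equation}
\label{Eq_Boxes}
\{r\zeta:\zeta\in I,\ \max(0,s_{j-1}-\eta)\le r\le s_j\},\qquad j=1,\dots,n,
\end{equation}
have images of diameter less than $\varepsilon-2\eta$ under $g_*$. Choose a core $\Omega$ whose lenses are so small that their images under $h$ have diameter less than $\eta$.

Let $\varphi\colon\ol\disk\to\ol\Omega$ be a Riemann map and put $E=\varphi^{-1}(\partial D)$. After precomposing $g_*$ with the radial extension of a circle homeomorphism, which preserves the property above, we have $g_*=h\circ\varphi$ on $E$. Lemma~\ref{Lem_Interpolation} gives a conformal pair $(g,R)$; let $\Phi$ be its conformal map. Put $h'=\Phi\circ\varphi^{-1}$ on $\ol\Omega$ and $h'=h$ outside $D$. These definitions agree on $\varphi(E)$. They send the boundary of the lens that belongs to a closed gap $I$ of $E$ onto the boundary of $g(S_I)$, where
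\[
S_I=\{r\zeta:\zeta\in I,\ R(\zeta)\le r\le1\}.
\]
Extend $h'$ over each lens by the Schoenflies theorem. The lenses and the sets $S_I$ form null families, so $h'$ is a homeomorphism.

Fix $I$, and let $m$ be a point where $R$ attains its minimum on $I$. For each $j$ with $R(m)<s_j<1$, let $I_j$ be the component of $\{R<s_j\}$ that contains $m$. The circular arcs $s_jI_j$ are nested cross-cuts of $S_I$. They divide it into $n'\le n$ pieces, arranged in a row.

Consider a point $r\zeta\in S_I$ on the outer side of the cross-cut $s_jI_j$. Either $r\ge s_j$, or an endpoint $b$ of $I_j$ lies between $m$ and $\zeta$. In the second case $s_j=R(b)\le R(\zeta)+\eta\le r+\eta$. So every piece lies in one of the sets \eqref{Eq_Boxes}, and its image under $g$ has diameter less than $\varepsilon$.

If $n'=1$ we are done. Otherwise identify $S_I$ with $[0,n']\times[0,1]$ in such a way that the pieces become the unit squares. Every straight segment from $(\lfloor n'/2\rfloor,1/2)$ to the boundary is covered by at most $\lceil n'/2\rceil$ of these squares. These segments are the radii of the required chart.
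\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Cells}]
Choose a cell $D_0$ and a homeomorphism $h_0$ of $\Cc$ whose restriction to $\Cc\sm\ol{D_0}$ is conformal but not M\"obius. The only cell of stage $0$ is $D_0$. Given $h_k$ and a null family of disjoint cells of stage $k$, apply Lemma~\ref{Lem_Halving} in all of them, with lenses of diameter less than $2^{-k}$. This gives a homeomorphism $h_{k+1}$, and the lenses are the cells of stage $k+1$.

For given $\varepsilon$ and $k$, all but finitely many images of the closed cells of stage $k$ have $\varepsilon$-radius $1$. If we keep $\varepsilon$ fixed, then after finitely many stages all images have diameter at most $2\varepsilon$. We then halve $\varepsilon$ and continue.

For $l>k$, the map $h_l$ agrees with $h_k$ outside the cells of stage $k$, and $h_l(D)=h_k(D)$ for each such cell $D$. So the maps $h_k$ and their inverses converge uniformly, and the limit $h$ is a homeomorphism. A point outside $K$ lies in only finitely many of the cells, because these shrink and have their boundaries in $K$. Hence it lies in a core or outside $\ol{D_0}$. Thus $h$ is conformal on $\Cc\sm K$, and it is not M\"obius.

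To find the curves, consider a cell with two marked boundary points, and choose a core with small lenses whose boundary contains both. Each of the two boundary arcs between the marked points, together with the closed lenses over its gaps, forms a \emph{string}. The two strings meet only in the marked points. We mark each lens by the endpoints of its gap.

Let $\Sigma_0,\Sigma_1$ be the strings of $D_0$ for marked points $a,b$. For a finite binary word $w$, obtain $\Sigma_{w0}$ and $\Sigma_{w1}$ by replacing every closed cell of $\Sigma_w$ by its first or its second string, with lenses whose diameters tend to $0$ uniformly as the words get longer. Then $\Sigma_{w0}\cap\Sigma_{w1}$ is countable.

Each $\Sigma_w$ contains a path from $a$ to $b$ along the boundaries of its cells, and passing to a longer word changes this path only within the closed cells. For an infinite word $\omega$ these paths converge uniformly. So the intersection of the corresponding compact sets $\Sigma_w$, which lies in $K$, contains an arc $\Gamma_\omega$ from $a$ to $b$. The Jordan curves $\Gamma_{0\omega}\cup\Gamma_{1\omega}$ have pairwise countable intersections.
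\end{proof}

\section{Proof of Theorem \ref{Thm_Main}}
\label{Sec_Proof}

Until the last subsection we assume that there are at least two clusters. We look at the other clusters from a fixed one. Either we see a null family that gives rise to a cell system, or we see an infinite nest. A single nest proves nothing, but if every fixed cluster sees one, then these nests cover each other and produce a Cantor set of circles.

\subsection{Visible Clusters}
A \emph{ring} of a cluster $Z$ is a Jordan curve contained in the image of a chain with endpoints in $Z$. By \eqref{Eq_Disjoint}, rings of different clusters are disjoint, and for $Y\ne Z$ the set $Y\cup Y^\circ$ lies on one side of every ring of $Z$.

Each component of the preimage of a ring is a ring. Indeed, it is a Jordan curve covered by finitely many lifts of a chain. Lifts in different clusters are disjoint, so one cluster suffices, and its lifts can be joined into a single chain. We will also use that if finitely many disjoint Jordan curves together separate two connected sets, then one of them does.

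\begin{definition}[Visible cluster]
Let $X$ be a fixed cluster. For a ring $\sigma$ of a cluster $Z\ne X$, let $B(\sigma)$ be the side of $\sigma$ that does not contain $X$. We say that $Z$ \emph{hides} another cluster if the latter lies in $B(\sigma)$ for some ring $\sigma$ of $Z$. A cluster other than $X$ is \emph{visible from $X$} if no cluster hides it.
\end{definition}

For disjoint rings, the domains $B(\sigma)$ are nested or disjoint. So hiding is a strict partial order, and the clusters that hide a given one are linearly ordered.

\begin{lemma}[Visible clusters are small]
\label{Lem_Visible}
The clusters visible from a fixed cluster $X$ form a null family.
\end{lemma}

\begin{proof}
If $Z$ is visible, then $f(Z)$ is visible or equal to $X$. For if a ring $\sigma$ of a third cluster separates $f(Z)$ from $X$, then $f^{-1}(\sigma)$ separates $Z$ from $X$. So does one of its components, and this is a ring of a cluster other than $X$ and $Z$.

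Call a cluster other than $X$ \emph{essential} if it has a ring $\sigma$ for which $B(\sigma)$ meets $P$. These domains are disjoint for different visible clusters, so at most $\#P$ visible clusters are essential.

If $f(Z)\ne X$ is not essential, then $f$ is injective on $Z\sm C$. To see this, join two points with the same image by a chain. Its image is a closed chain, which does not separate $P$ by Proposition~\ref{Prop_Topology}(3). So it is contractible in $\Cc\sm P$, and its lifts are closed.

If $Z$ is visible of generation $k$, then $Z,f(Z),\dots,f^{k-1}(Z)$ are distinct visible clusters. Hence $Z$ has at most $d^{\,\#P+1}$ vertices of level $k$, and Lemma~\ref{Lem_Structure}(3) applies.
\end{proof}

\begin{proposition}[Visible clusters give cells]
\label{Prop_Visible}
Suppose that for some fixed cluster $X$, every other cluster is visible or hidden by a visible one. Then there is a cell system in $J$.
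\end{proposition}

\begin{proof}
By Lemma~\ref{Lem_Structure}(2) and Proposition~\ref{Prop_Topology}(2), the complementary components of the closure of a cluster are Jordan domains. For visible $Z$, let $H_Z$ be the component of $\Cc\sm\ol Z$ that contains $X$, and put $\hat Z=\Cc\sm\ol{H_Z}$. This Jordan domain contains $Z$ and all clusters hidden by $Z$, and its boundary lies in $\partial Z$. By Lemma~\ref{Lem_Visible}, the $\hat Z$ form a null family.

Any two of them are nested or disjoint. Indeed, if $Z'$ lies in a component $H\ne H_Z$ of $\Cc\sm\ol Z$, then $\Cc\sm\ol H$ is connected, contains $X$ and avoids $\ol{Z'}$; so $\hat Z'\subset H\subset\hat Z$. If instead $Z'\subset H_Z$ and $Z\subset H_{Z'}$, then $\hat Z$ avoids $\ol{Z'}$ and hence lies in $H_{Z'}$.

Let $\Omega_1,\Omega_2,\dots$ be the maximal ones among the $\hat Z$. They are disjoint and cover $F\sm X$. By Theorem~\ref{Thm_Contact}, their closures meet each other and $\ol X$ in countable sets. Call a Jordan domain $D$ a cell if it is disjoint from $X$, and if each $\Omega_i$ that meets $D$ lies in $D$ and has only countably many boundary points on $\partial D$. The boundary of a cell lies in $J$, and every component of $\Cc\sm\ol X$ is a cell.

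Let a cell $D$, a finite set $E_0\subset\partial D$ and $\eta>0$ be given. Identify $\ol D$ with $\ol\disk$ and enlarge $E_0$ to a sufficiently dense finite set. Join consecutive points of $E_0$ by circular arcs in $D$ that cut off disjoint regions of diameter less than $\eta$. Let $G$ be the remaining Jordan domain. For given endpoints and given $i$, at most one such open arc cuts off $\Omega_i$ and also meets $\ol{\Omega_i}$. By avoiding countably many arcs, we can therefore assume that $\ol{\Omega_i}\cap\ol G\subset E_0$ whenever $\Omega_i\subset D\sm G$.

Let $O\subset D$ be the union of $G$ and all $\Omega_i$ that meet $G$. As the family is null, $\ol O$ is the union of the closures of these domains, and it is locally connected by Proposition~\ref{Prop_Topology}(1). Being the closure of a domain, it has no cut point. So the component $H$ of $\Cc\sm\ol O$ that contains $\Cc\sm\ol D$ is a Jordan domain.

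Put $\Omega=\Cc\sm\ol H$. Then $O\subset\Omega\subset D$ and $\partial\Omega\subset\partial O$, and $\partial\Omega\cap\partial D=\ol O\cap\partial D$ is countable and contains $E_0$. Thus $\Omega$ is a core, and its lenses have diameter less than $\eta$. If $\Omega_i$ meets a lens, then it avoids $\ol O$, so it lies in that lens. Its closure meets $\partial D\cup\ol O$ in a countable set. Hence the lenses are cells.
\end{proof}

\subsection{Infinite Nests}
Now we treat the remaining case.

\begin{proposition}[Nests give a Cantor set of circles]
\label{Prop_Nests}
Suppose that the hypothesis of Proposition~\ref{Prop_Visible} fails for every fixed cluster. Then there are a Cantor set $\Lambda\subset(0,\infty)$ of length zero and a quasiconformal homeomorphism $\Phi$ of $\Cc$ such that $\Phi(\{z:|z|\in\Lambda\})\subset J$.
\end{proposition}

\begin{proof}
Let $X$ be a fixed cluster. A \emph{nest for $X$} is a sequence of rings $\gamma_j$ of distinct clusters other than $X$ with $\ol{B(\gamma_j)}\subset B(\gamma_{j+1})$. Its \emph{domain} $V=\bigcup_jB(\gamma_j)$ is simply connected, so $\partial V$ is connected. We call $V$ \emph{exposed} if $\ol V$ lies in no $B(\sigma)$. A \emph{tail} of $V$ is an annulus $V\sm\ol{B(\sigma)}$, where $\sigma$ is a ring with $\ol{B(\sigma)}\subset V$.

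By assumption, some cluster $Z_0\ne X$ is neither visible nor hidden by a visible cluster. The clusters that hide $Z_0$ thus form a non-empty countable linear order without last element. A cofinal sequence in this order gives a nest with exposed domain.

\begin{claim}
\label{Claim_Inside}
Let $V$ be exposed. If $B(\sigma)$ meets $V$ and $\ol{B(\sigma)}\subset B(\sigma')$ for rings $\sigma,\sigma'$, then $\ol{B(\sigma)}\subset V$. In particular, two exposed domains for $X$ are equal or disjoint.
\end{claim}

For large $j$, the ring $\gamma_j$ is disjoint from $\sigma$ and $B(\gamma_j)$ meets $B(\sigma)$, so these two domains are nested. If $B(\gamma_j)\subset B(\sigma)$ for all large $j$, then $\ol V\subset B(\sigma')$, which is excluded. This proves Claim~\ref{Claim_Inside}.

The domain of a nest contains a Fatou component, and hence an iterated preimage of a point of $P$. So we can choose $Q=f^{-m}(P)$ such that for every fixed cluster $X$ the set $\mathcal V_X$ of exposed domains that meet $Q$ is non-empty. It is finite by Claim~\ref{Claim_Inside}. Note that $f(Q)\subset Q$ and that every fixed cluster meets $Q$.

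\begin{claim}
\label{Claim_Image}
For each $V\in\mathcal V_X$ there is $V'\in\mathcal V_X$ such that $f$ maps a tail of $V$ onto a tail of $V'$ as a covering, sending the end at $\partial V$ to the end at $\partial V'$.
\end{claim}

We may assume that all $\gamma_j$ separate $Q$. Then the loop $f\circ\gamma_j$ is not contractible in $\Cc\sm Q$, so $f(\gamma_j)$ contains a ring $\sigma_j$ that separates $Q$. After passing to a subsequence, the $\sigma_j$ belong to distinct non-fixed clusters, they all divide $Q$ in the same way, and $\sigma_j$ lies between $\sigma_{j-1}$ and $\sigma_{j+1}$. By \eqref{Eq_Disjoint}, so does the whole set $f(\gamma_j)$. Let $A'$ be the union of the open annuli between $\sigma_1$ and $\sigma_j$. It is an annulus that avoids $Q$.

Infinitely many $\gamma_j$ lie in one component $A$ of $f^{-1}(A')$. This is an annulus that avoids $Q$, so they are essential curves in it. One end of $A$ is bounded by a ring $\hat\sigma$ over $\sigma_1$, and these $\gamma_j$ tend to the other end. Hence $A$ is the tail $V\sm\ol{B(\hat\sigma)}$. Moreover, $f(\partial V)$ lies in $\ol{A'}$ and is separated from $\sigma_1$ by every $\sigma_j$ with $j\ge2$.

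No domain $B(\sigma)$ contains $f(\partial V)$. Otherwise a component $\sigma^*$ of $f^{-1}(\sigma)$ would separate $\partial V$ from $X$, and then $\ol V\subset B(\sigma^*)$. Applied to $\sigma=\sigma_j$, this shows that $(\sigma_j)$ is a nest for $X$. Its domain $V'$ meets $Q$ and has $A'$ as a tail. It is exposed because $\ol{V'}\supset f(\partial V)$. This proves Claim~\ref{Claim_Image}.

By finiteness, there are $p\ge1$ and, for each fixed cluster $X$, a domain $V_X\in\mathcal V_X$ such that $f^p$ maps a tail of $V_X$ onto a tail of $V_X$ in this way. Choose two consecutive rings $\gamma_X^-$ and $\gamma_X$ of its nest, and put
\[
B_X=B(\gamma_X),\qquad A_X=V_X\sm\ol{B_X},\qquad A_X^+=V_X\sm\ol{B(\gamma_X^-)}.
\]
We choose them so far out that $A_X$ lies in the image tail, that $A_X^+$ avoids $Q$, and that no ring of the nest from $\gamma_X^-$ on belongs to a fixed cluster. A fixed cluster $Y$ meets $Q$, so it cannot lie between two of these rings. Therefore $Y\cup Y^\circ$ lies either in $B(\gamma_X^-)$ or outside $V_X$.

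One component of $f^{-p}(A_X)$ is a tail of $V_X$. Its boundary ring belongs to a different cluster than $\gamma_X$, because the cluster of $\gamma_X$ is not periodic. Both rings surround $V_X\cap Q$, so the two tails are strictly nested. The modulus of $A_X$ is finite and does not increase under taking preimages, so the new tail is the smaller one. By induction, for every positive multiple $n$ of $p$ there is a tail $A_X^n\subset A_X$ that is a component of $f^{-n}(A_X)$. Let $\gamma_X^n\subset A_X$ be its boundary ring.

Fix a multiple $n$ of $p$ such that each $f^n(\gamma_X)$ lies in $t(X)^\circ$ for a fixed cluster $t(X)$. Let $\mathcal X$ be a cycle of the self-map $t$ of the finite set of fixed clusters. Write $X\to Y$ if some component of $f^{-n}(A_Y)$ is an essential subannulus of $A_X$ with closure in $V_X$.

\begin{claim}
\label{Claim_Arrow}
For each $Y\in\mathcal X$ there is $X\in\mathcal X$ with $X\to Y$.
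\end{claim}

Suppose first that $t(Y)$ lies outside $V_Y$. Then $f^n$ maps $\gamma_Y$ and $\gamma_Y^n$ into different components of $\Cc\sm A_Y$. So some component of $f^{-n}(A_Y)$ lies between these two rings and separates them. Thus $Y\to Y$.

Otherwise $t(Y)\subset B_Y$. Since $Y$ itself lies outside $V_Y$, the cycle contains a cluster $X\subset B_Y$ such that $t(X)$ lies outside $V_Y$. The component of $f^{-n}(\ol{B_Y})$ that contains $X$ avoids $\gamma_X$. So one of its finitely many boundary rings, say $\sigma$, separates $\gamma_X$ from $X$.

The component of $f^{-n}(A_Y^+)$ that contains $\sigma$ is an annulus that avoids $X$ and $\gamma_X$. On the side of $\sigma$ that faces $X$, it is bounded by a ring $\sigma'$ over $\gamma_Y^-$. Its part on the other side is a component of $f^{-n}(A_Y)$, which lies between $\sigma$ and $\gamma_X$. Claim~\ref{Claim_Inside}, applied for the cluster $X$, gives $\ol{B(\sigma)}\subset V_X$. Thus $X\to Y$, and Claim~\ref{Claim_Arrow} is proved.

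Following arrows backwards, we find a cycle $X\to\dots\to X$, say of length $l$. Pulling back along it gives a component of $f^{-ln}(A_X)$ that is essential in $A_X$ and has its closure in $V_X$. The tail $A_X^{ln}$ is a second essential component. So for $g=f^{3ln}$, the set $g^{-1}(A_X)$ has at least eight components that are essential subannuli of $A_X$. Two of them have disjoint closures contained in $A_X$. After shrinking $A_X$ slightly, we obtain an annulus $A$ with analytic boundary and two essential subannuli $A_1,A_2$ with disjoint closures in $A$ such that each $g\colon A_i\to A$ is a covering, say of degree $d_i$.

The rest is the usual pullback argument; compare \cite{McMullen}. Gr\"otzsch's inequality gives $1/d_1+1/d_2<1$. Hence there is a model with the same degrees and orientations in which all annuli are round and centered at $0$ and the maps are $c_iz^{\pm d_i}$. Its non-escaping set is $\{z:|z|\in\Lambda\}$ for a Cantor set $\Lambda$ of length zero.

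Let $\Phi_0$ be a quasiconformal homeomorphism of $\Cc$ that maps the model annulus onto $A$. Obtain $\Phi_1$ by lifting $\Phi_0$ to the two subannuli and interpolating quasiconformally on the three remaining annuli, in such a way that $\Phi_1$ is homotopic to $\Phi_0$ relative to the complement of the model annulus. Repeated lifting gives maps $\Phi_k$ of uniformly bounded dilatation. A limit $\Phi$ sends the non-escaping set of the model to points whose $g$-orbits stay in $A$. These points lie in $J$, because $A$ meets no fixed Fatou component.
\end{proof}

\subsection{Conclusion of the Proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Main}]
Suppose first that $F$ is a single cluster. Then a point of $F\sm C$ is joined to each of its preimages by a chain, and Proposition~\ref{Prop_Removable} gives \eqref{M1} and \eqref{M2}. Any two Fatou components are joined by a rigid path, which gives \eqref{M3}.

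To deduce \eqref{M4}, suppose that $\mathcal G$ is an uncountable family of Jordan curves in $J$ with pairwise countable intersections. Put two Fatou components in the same class if only countably many curves of $\mathcal G$ separate them. This is an equivalence relation. Each curve separates some pair of components and there are countably many pairs, so there are at least two classes. All but countably many curves leave every class on one side. So any two classes are separated by two distinct curves $\gamma,\gamma'\in\mathcal G$, and their closures meet only in $\gamma\cap\gamma'$. This is a splitting, contrary to \eqref{M3}.

Now suppose that there are at least two clusters. By Theorem~\ref{Thm_Contact} they form a splitting, so \eqref{M3} fails. If Proposition~\ref{Prop_Visible} applies, then \eqref{M1} and \eqref{M4} fail by Proposition~\ref{Prop_Cells}.

Otherwise Proposition~\ref{Prop_Nests} applies, and \eqref{M4} clearly fails. That \eqref{M1} fails is classical. Let $\mu$ be a non-atomic probability measure on $\Lambda$. The homeomorphism $H(z)=z\exp\bigl(\mu([0,|z|])\bigr)$ is conformal where $|z|\notin\Lambda$. It is not absolutely continuous on any radial line, so it is not quasiconformal. The map $H\circ\Phi^{-1}$ is quasiconformal on $F$. By the measurable Riemann mapping theorem, we can postcompose it with a quasiconformal homeomorphism of $\Cc$ so that it becomes conformal on $F$. The result is not M\"obius, since $H$ is not quasiconformal.

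In both cases \eqref{M2} fails as well, because it implies \eqref{M1} by the last paragraph of the proof of Proposition~\ref{Prop_Removable}.
\end{proof}

\section{Critically Fixed Maps and Newton Maps}
\label{Sec_Examples}

We use two known results. Hlushchanka \cite[Theorem~2]{Hlushchanka} showed that every critically fixed rational map arises by blowing up the edges of a connected planar graph in the sense of Pilgrim and Tan Lei \cite{PT}. In particular, there is a connected graph with vertex set $P$ in which each edge has two distinct lifts that are isotopic to it relative to $P$. Wang, Yin and Zeng \cite{WYZ} showed that an immediate root basin of the Newton map of a polynomial is a Jordan domain if the map has degree two on it.

\begin{proof}[Proof of Theorem~\ref{Thm_Examples}]
Let $f$ be critically fixed. From an edge of its graph, remove two short end segments that lie in the immediate basins, and call the remaining path $\gamma$. The two isotopies show that $\gamma$ is homotopic in $\Cc\sm P$ to $a_i\gamma_ib_i$ for $i=1,2$, where $\gamma_1\ne\gamma_2$ are lifts of level one and $a_i,b_i$ are paths in $F\sm P$. By Lemmas~\ref{Lem_Fatou} and \ref{Lem_Doubling}, the path $\gamma$ is summable.

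Let $z_0\notin P$ be a point of an immediate basin. The graph is connected and contains $P$, so every loop at $z_0$ in $\Cc\sm P$ is homotopic to a concatenation of such paths $\gamma^{\pm1}$ and of paths in $F\sm P$. Hence all these loops are summable, and their lifts join any two preimages of $z_0$. One preimage lies in the same immediate basin as $z_0$. So Proposition~\ref{Prop_Removable} applies.

Now let $f(z)=\bigl((d-1)z^d+1\bigr)/(dz^{d-1})$ be the Newton map of $z^d-1$. Its critical points are the roots, which are simple critical points, and $0$, which is mapped to the repelling fixed point $\infty$. So $f$ is postcritically finite, and its immediate basins are Jordan domains. Every other Fatou component is mapped conformally onto one of them, so its Riemann map is injective on the boundary, and it is a Jordan domain too. We show that the individual components form a splitting.

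Suppose that two components $U\ne V$ have uncountably many common boundary points. One of them is not critical, and the Jordan domain $f(U)$ is locally connected at the image of this point. It follows that $f(U)\ne f(V)$. By iterating, we may assume that $U$ and $V$ are different immediate basins.

The lines through $0$ whose arguments are odd multiples of $\pi/d$ are invariant when completed by $\infty$. So each immediate basin lies in the open sector of angle $2\pi/d$ that is centered at its root. The forward invariant set $\partial U\cap\partial V$ therefore lies in the closure of a single boundary ray of these sectors. If $t$ is the real coordinate on the corresponding line that equals $|z|$ on this ray, then $f$ acts by
\[
t\longmapsto\frac{d-1}{d}\,t-\frac{1}{d\,t^{d-1}} .
\]
No orbit of this map stays positive. So every point of $\partial U\cap\partial V$ is an iterated preimage of $\infty$, and there are only countably many of these. This contradiction shows that $F$ has a splitting, and $J$ is not removable by Theorem~\ref{Thm_Main}.
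\end{proof}

\end{document}
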